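# Volterra type formulas for the resolvent on hyperbolic space and the Bethe–Sommerfeld conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the Bethe–Sommerfeld conjecture on real hyperbolic space of every dimension $\ge2$. If a bounded real potential $V$ is invariant under a cocompact discrete group of isometries, then the spectrum of $-\Delta+V$ has finitely many gaps and contains a half-line on which it is purely absolutely continuous. No smoothness of $V$ is required. The main tool is a factorization of the resolvent into two Volterra operators along a family of horospheres. Exponential mixing of the frame flow allows us to continue both factors through the spectrum.

## Introduction

The Bethe–Sommerfeld conjecture asserts that, in dimension at least two, the spectrum of a Schrödinger operator $-\Delta+V$ with periodic potential contains a half-line.

In Euclidean space it was proved by V.Popov, M.Skriganov [PS] and B.Dahlberg, E.Trubowitz [DT] in dimension two, by M.Skriganov [Sk] in dimension three, by B.Helffer, A.Mohamed [HM] in dimension four, and by L.Parnovski [P] for smooth potentials in all dimensions. Absolute continuity of the spectrum goes back to L.Thomas [T]. All these proofs start from the Floquet decomposition over the characters of the lattice.

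Now let $\mathbb H$ be the real hyperbolic space of dimension $m+1\ge2$, and let $V$ be invariant under a cocompact discrete group $\Gamma$ of isometries. This group is not amenable, and its characters do not describe the spectrum in $L^2(\mathbb H)$. By the $C^*$-algebraic method of T.Sunada [Su] and J.Brüning, T.Sunada [BS], a bounded interval meets only finitely many gaps. L.Karp and N.Peyerimhoff [KP] estimated the lengths of the gaps for smooth potentials. Hyperbolic versions of the conjecture, also with magnetic fields, are discussed by M.Marcolli and V.Mathai [MM]. To our knowledge, an infinite sequence of gaps has not been excluded before, even for smooth potentials on the hyperbolic plane.

*Main result*

**Theorem.** *Let $\Gamma$ be a cocompact discrete group of isometries of $\mathbb H$, and let $\kappa>0$. There is $c=c(\Gamma,\kappa)>0$ with the following property. If $V\in L^\infty(\mathbb H)$ is real and $\Gamma$-invariant, $k_0\ge\kappa$, and*
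$$\|V\|_\infty\le \frac{c\,k_0}{\log^2(3+k_0)},$$
*then the spectrum of $-\Delta+V$ in $L^2(\mathbb H)$ contains $[m^2/4+k_0^2,\infty)$ and is purely absolutely continuous in the interior of this half-line.*

Every bounded $V$ satisfies the hypothesis for large $k_0$. The proof has three steps.

First, we write the free resolvent as a product $AA^\top$, where $A$ is a Volterra operator with respect to the horospheres centered at one point at infinity. The perturbed resolvent has a similar factorization, in the sense of I.Gohberg and M.Krein [GK], as soon as an operator Riccati equation is solved. This equation plays the part of the recursion for Green functions on a tree, whose stability was used by A.Klein [Kl] for the Anderson model.

Second, we solve the Riccati equation in a strip which reaches beyond the spectrum, for a coupling constant as small as a negative power of the energy. Periodicity enters here, through the equidistribution of expanding horospheres. The estimate is of the kind used for transfer operators of Anosov flows, see C.Liverani [L].

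Third, we interpolate, for each term of the Born series, between the resulting crude bound beyond the spectrum and the trivial bound off the spectrum. This makes the series converge on the spectrum itself.

*Further results*

We also obtain that the weighted resolvent continues holomorphically through the half-line, and that the total number of gaps is finite (§4). Taking $k_0=\kappa$ shows that a small potential opens no gap above a prescribed energy greater than $m^2/4$. Magnetic fields, variable metrics and groups with cusps are not treated.

## §1. A Volterra type formula for the free resolvent

We write the points of the upper half-space $\mathbb H$ as $(u,e^{-r})$, with $u\in\mathbb R^m$, $r\in\mathbb R$. The volume element is $e^{mr}du\,dr$. Multiplication by $e^{mr/2}$ maps $L^2(\mathbb H)$ unitarily onto $L^2=L^2(du\,dr)$ and transforms $-\Delta-m^2/4$ into
$$H_0=-\partial_r^2-e^{-2r}\Delta_u .$$
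For $\operatorname{Re}\nu>0$ put $R_0=(H_0+\nu^2)^{-1}$. The energy $k^2+i0$ corresponds to $\nu=-ik$.

*Notation*

We always assume $|\operatorname{Re}\nu|<1/4$, and put $\Lambda=2+|\nu|$, $\langle u\rangle=(1+|u|^2)^{1/2}$. Constants $C$ do not depend on $\nu$. We write $a\lesssim b$ if $a\le C\Lambda^Nb$, where $C$ and $N$ depend only on $m$, $\Gamma$ and the orders of the derivatives and weights involved. All kernels below are holomorphic in $\nu$. By Cauchy's formula, the corresponding operators are therefore holomorphic in norm wherever we bound them locally uniformly.

Put
$$F(x)=\sum_{j\ge0}\frac{(x/2)^{2j}}{j!\,(\nu+1)_j},\qquad\text{so that}\qquad F''+\frac{2\nu+1}{x}F'=F. \tag{1.1}$$
Here $(a)_j=a(a+1)\cdots(a+j-1)$, and $F$ is a constant multiple of $x^{-\nu}I_\nu(x)$. If $\eta$ is the variable dual to $u$, then $\phi(r,\eta)=e^{-\nu r}F(e^{-r}|\eta|)$ satisfies
$$\partial_r^2\phi=(e^{-2r}|\eta|^2+\nu^2)\phi. \tag{1.2}$$

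**Lemma 1.1.** *The function $|F|$ increases on $[0,\infty)$, and $F(0)=1$. The function $z(\eta)=|\eta|F'(|\eta|)/F(|\eta|)$ is smooth on $\mathbb R^m$, vanishes at $0$, and*
$$\operatorname{Re}z(\eta)\ge\max\Big(0,\ \frac{|\eta|}{3\Lambda}-3\Big),\qquad |\partial^\alpha z(\eta)|\lesssim\langle\eta\rangle^{1-|\alpha|}. \tag{1.3}$$

*Proof:* Let $a=\operatorname{Re}\nu$ and $x=|\eta|$. The series for the product of two Bessel functions [W, §5.41], applied to $I_\nu I_{\bar\nu}$, gives
$$|F(x)|^2=\sum_{j\ge0}p_j,\qquad p_j=\frac{(2a+j+1)_j}{j!\,|(\nu+1)_j|^2}\Big(\frac x2\Big)^{2j}\ge0 .$$
Hence $|F|$ increases and $\operatorname{Re}z=\sum jp_j/\sum p_j\ge0$. Moreover, for $x>0$,
$$\frac{p_{j+1}}{p_j}=\frac{(2a+2j+1)(2a+2j+2)}{(2a+j+1)(j+1)}\cdot\frac{x^2}{4|\nu+j+1|^2}\ge\frac{x^2}{4\Lambda^2(j+1)^2}.$$
Let $J$ be the integer part of $x/(3\Lambda)$. Then $p_j\le2^{j-J}p_J$ for $j\le J$, so $\sum(j-J)p_j\ge-2p_J$. Thus $\operatorname{Re}z\ge J-2$, which proves the first inequality.

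For $|\eta|\le1$ the second inequality follows from the series (1.1) and $|F|\ge1$. For $x\ge1$ it is enough to show that $\zeta=F'/F$ satisfies $|\zeta^{(j)}(x)|\lesssim x^{-j}$.

Put $x_0=18\Lambda$ and $\beta=2\nu+1$. Then $\operatorname{Re}\beta>0$, and $\operatorname{Re}\zeta\ge1/(6\Lambda)$ on $[x_0,\infty)$. By (1.1), $F'(x)=\int_0^x(s/x)^\beta F(s)\,ds$, whence
$$|\zeta(x)|\le\int_0^x|F(s)/F(x)|\,ds\le x_0+6\Lambda .$$
This is the case $j=0$. We next use the equation $\zeta'=1-\zeta^2-\beta\zeta/x$. On $[1,x_0]$ it bounds every derivative of $\zeta$ by a power of $\Lambda$, which suffices there. On $[x_0,\infty)$ we differentiate it $j$ times and obtain, by induction,
$$|\zeta^{(j+1)}+(2\zeta+\beta/x)\zeta^{(j)}|\lesssim x^{-j}.$$
The coefficient of $\zeta^{(j)}$ has real part at least $1/(3\Lambda)$. Therefore
$$|\zeta^{(j)}(x)|\lesssim e^{-(x-x_0)/(3\Lambda)}+\int_{x_0}^xe^{-(x-s)/(3\Lambda)}s^{-j}ds\lesssim x^{-j}.$$
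Lemma 1.1 is proved.

For $t>0$ let $q_t(u)$ be the convolution kernel of the Fourier multiplier
$$Q_t(\eta)=\frac{F(e^{-t}|\eta|)}{F(|\eta|)}=\exp\Big(-\int_0^tz(e^{-s}\eta)\,ds\Big). \tag{1.4}$$
The kernel is radial, and $|Q_t|\le1$.

**Lemma 1.2.**

i) *For $0<t\le1$ and every $L$,*
$$\int\langle u\rangle^L\big(|q_t|+t|\nabla_uq_t|+t|\partial_tq_t|\big)\,du\lesssim1 .$$

ii) *For $t\ge1/3$, every Schwartz seminorm of $q_t$ is $\lesssim1$, and every Schwartz seminorm of $\partial_t^jq_t$, $j\ge1$, is $\lesssim e^{-t}$. In particular $q_t$ has a limit $q_\infty$, and the seminorms of $q_t-q_\infty$ are $\lesssim e^{-t}$.*

*Proof:* By (1.3), $|Q_t(\eta)|\lesssim(1+\min(t,1)|\eta|)^{-L}$ for every $L$.

i) The derivatives of order $\alpha$ of the exponent in (1.4) are $\lesssim t\langle\eta\rangle^{1-|\alpha|}$. Take $\chi_0\in C_c^\infty(\mathbb R^m)$ equal to $1$ near $0$. Each of the symbols $S=Q_t-\chi_0(t\eta)$, $\ t\eta_iQ_t$, $\ t\partial_tQ_t$ satisfies, for all $\alpha$,
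$$|\partial_\eta^\alpha S|\lesssim t\langle\eta\rangle^{1-|\alpha|}(1+t|\eta|)^{-2}.$$
So the dyadic piece of $S$ with $\langle\eta\rangle\approx2^l$ has a kernel of norm $\lesssim t2^l(1+t2^l)^{-2}$ in $L^1(\langle u\rangle^Ldu)$. The sum over $l$ is bounded uniformly in $t$. The kernel of $\chi_0(t\eta)$ is bounded in the same space.

ii) The $\eta$-derivatives of positive order of the exponent are $\lesssim1$, uniformly in $t$. Also $\partial_tQ_t=-z(e^{-t}\eta)Q_t$. Since $z(0)=0$, the function $z(e^{-t}\eta)$ and all its derivatives in $(t,\eta)$ are $\lesssim e^{-t}\langle\eta\rangle$. This gives the assertions for $Q_t$, hence for $q_t$. Lemma 1.2 is proved.

For $r>s$ let $P(r,s)$ be the Fourier multiplier $\phi(r,\eta)/\phi(s,\eta)$. With $t=r-s$,
$$P(r,s)f(u_0)=e^{-\nu t}\int q_t(u)f(u_0+e^{-s}u)\,du . \tag{1.5}$$
We regard functions of $(u,r)$ as functions of $r$ with values in $L^2(\mathbb R^m)$ and put
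$$Af(r)=\int_{-\infty}^rP(r,s)f(s)\,ds,\qquad A^\top f(s)=\int_s^\infty P(r,s)f(r)\,dr .$$
The sign $\top$ denotes the transpose for the bilinear pairing. Finally, introduce the weight
$$\omega(u,r)=\langle e^ru\rangle^{-m}\le1 .$$

**Proposition 1.**

i) *For $\operatorname{Re}\nu>0$ the operator $A$ is bounded on $L^2$, and $R_0=AA^\top$.*

ii) *The operator $\omega A\omega^{-1}$ is bounded on $L^2$ and holomorphic in the whole strip $|\operatorname{Re}\nu|<1/4$, with norm $\lesssim1$.*

*Proof:* i) Boundedness follows from $\|P(r,s)\|\le e^{-(r-s)\operatorname{Re}\nu}$. Take the Fourier transform in $u$ and put $Z=\partial_r\phi/\phi$. For almost every $\eta$ we have $(\partial_r-Z)Af=f$ and $(-\partial_r-Z)A^\top f=f$. By (1.2),
$$(-\partial_r-Z)(\partial_r-Z)=-\partial_r^2+e^{-2r}|\eta|^2+\nu^2 .$$
Thus $AA^\top f$ is an $L^2$ solution of $(H_0+\nu^2)\psi=f$ in the sense of distributions. It equals $R_0f$, because $H_0$ is essentially self-adjoint on $C_c^\infty$.

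ii) We claim that the operator $f\mapsto\langle e^tu\rangle^{-m}\,q_t*(\langle u\rangle^mf)$ has norm $\lesssim e^{-mt/2}$ on $L^2(\mathbb R^m)$. By Lemma 1.2, the operator $f\mapsto\langle u\rangle^{-m}\,q_t*(\langle u\rangle^mf)$ has norm $\lesssim1$ on $L^2$, and for $t\ge1$ also from $L^2$ to $L^\infty$. The remaining factor $(\langle u\rangle/\langle e^tu\rangle)^m$ is at most $1$. It is at most $Ce^{-mt}$ on $|u|\ge1$, and its $L^2$ norm on $|u|\le1$ is at most $Ce^{-mt/2}$. The claim follows.

After a dilation in $u$, the claim gives
$$\|\omega(\cdot,r)P(r,s)\omega(\cdot,s)^{-1}\|\lesssim e^{(1/4-m/2)(r-s)}.$$
Since $m\ge1$, Young's inequality in $r$ completes the proof of Proposition 1.

## §2. Kernels and estimates for the linearized Riccati equation

Let $G$ be the group of orientation preserving isometries of $\mathbb H$. Passing to a subgroup of index at most two, we assume $\Gamma\subset G$. The compact manifold $X=\Gamma\backslash G$ carries an invariant probability measure, and we give it a metric coming from a left invariant Riemannian metric on $G$. A function $f$ on $\Gamma\backslash\mathbb H$ is regarded as the function $g\mapsto f(g\cdot(0,1))$ on $X$.

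*Notation*

Let $n_u\in G$ be the translation by $u$, let $a_t$ be the dilation by $e^{-t}$, and let $M=SO(m)$ be the group of rotations in $u$, with Haar probability measure $d\mu$. Then $n_ua_r\cdot(0,1)=(u,e^{-r})$ and $a_tn_v=n_{e^{-t}v}a_t$.

The Lie algebra of $G$ is $\mathfrak n\oplus\mathfrak a\oplus\mathfrak m\oplus\bar{\mathfrak n}$, where the first three summands correspond to these subgroups. The operator $\operatorname{Ad}(a_{-t})$ acts on the four summands by $e^t,1,1,e^{-t}$, and $\operatorname{Ad}(n_{-u})$ is a polynomial of degree two in $u$.

We write $[f]$ for the Hölder seminorm of exponent $1/2$ on $X$, and $\|f\|_{1/2}=\|f\|_\infty+[f]$. Right translation by $h$ has Lipschitz constant at most $\|\operatorname{Ad}h^{-1}\|$, so
$$[f(\cdot\,n_ua_t)]\le C\langle u\rangle e^{t/2}[f],\qquad t\ge0. \tag{2.1}$$

We use the exponential mixing of the frame flow ([Mo], [KM, §2.4]): there are $\ell$ and $\delta_0>0$ such that, for $f_1,f_2\in C^\ell(X)$ and $t\ge0$,
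$$\Big|\int_Xf_1(g)f_2(ga_t)\,dg-\int_Xf_1\int_Xf_2\Big|\le Ce^{-\delta_0t}\|f_1\|_{C^\ell}\|f_2\|_{C^\ell}. \tag{2.2}$$

Let $\psi(u,t,\mu)$ be smooth on $\mathbb R^m\times(0,\infty)\times M$, compactly supported in $t$, and rapidly decreasing in $u$ with all derivatives. Put
$$E_\psi f(g)=\int\psi(u,t,\mu)f(gn_ua_t\mu)\,du\,dt\,d\mu,\qquad \|\psi\|_L=\max_{|\alpha|\le L}\sup\,\langle u\rangle^L|\partial^\alpha\psi| ,$$
where the derivatives are taken in all the variables.

**Lemma 2.1.**

i) *If $f\in L^\infty(\Gamma\backslash\mathbb H)$, then*
$$\|E_\psi f\|_{C^1}\le C\|f\|_\infty\int\langle u\rangle^2\big(|\psi|+|\nabla_{u,t}\psi|\big)\,du\,dt\,d\mu .$$

ii) *There are $L$ and $\delta\in(0,1/16]$ such that, if $\psi$ is supported in $|t-j|\le1$, $j\ge1$, and $\int_Xf=0$, then*
$$\|E_\psi f\|_{1/2}\le Ce^{-4\delta j}\|\psi\|_L\|f\|_{1/2}.$$
*For $f\in L^\infty(\Gamma\backslash\mathbb H)$ with mean zero, this holds with $\|f\|_\infty$ in place of $\|f\|_{1/2}$.*

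*Proof:* i) We have $E_\psi f(g)=\int_{\mathbb H}\Psi(x)f(gx)\,dx$, where $\Psi(u,e^{-t})=e^{-mt}\int\psi\,d\mu$. Differentiation in $g$ along a left invariant field amounts to applying a Killing field to $\Psi$. In the coordinates $(u,t)$ the Killing fields are spanned by the translations, the rotations, $D=u\cdot\partial_u-\partial_t$, and $2u_iD-(|u|^2+e^{-2t})\partial_{u_i}$. Their coefficients are $O(\langle u\rangle^2)$ for $t>0$, which gives i).

ii) First let $f\in C^1(X)$ have mean zero. We show that, for some $L$ and $\delta_1\in(0,1]$,
$$\|E_\psi f\|_\infty\le Ce^{-\delta_1j}\|\psi\|_L\|f\|_{C^1}. \tag{2.3}$$
This is the thickening argument of Margulis (see [KM]). Fix $t$ and $\mu$, and absorb $\mu$ into $f$. By a partition of unity in $u$ and a translation of $g$, it suffices to estimate $\int\psi(u)f(gn_ua_t)\,du$, uniformly in $g$, for $\psi$ supported in a fixed ball. Normalize $\|\psi\|_{C^\ell}=\|f\|_{C^1}=1$.

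Let $b$ run over the subgroup with Lie algebra $\mathfrak a\oplus\mathfrak m\oplus\bar{\mathfrak n}$. If $b$ is within $\sigma$ of the identity, then $a_{-t}ba_t$ is within $C\sigma$ of it. With an error $O(\sigma)$ we may therefore replace $n_u$ by $n_ub$, average in $b$ against a smooth bump of width $\sigma$, and mollify $f$ at scale $\sigma$. In the coordinates $n_ub$ the Haar measure of $G$ is a product measure. So the new integral is a correlation as in (2.2), and it is $O(\sigma^{-\ell'}e^{-\delta_0t})$ for some $\ell'$. The choice $\sigma=e^{-\delta_0t/(\ell'+1)}$ gives (2.3).

Next differentiate $E_\psi f$ along a left invariant field $Y$. We have $e^{sY}n_u=n_u\exp(s\operatorname{Ad}(n_{-u})Y)$. The components of $\operatorname{Ad}(n_{-u})Y$ in $\mathfrak n$, $\mathfrak a$, $\mathfrak m$ act on $f(gn_ua_t\mu)$ as derivatives in $u$, $t$, $\mu$, with coefficients of degree at most two in $u$. We integrate these terms by parts. The component in $\bar{\mathfrak n}$ acquires the factor $e^{-t}$ when it is moved past $a_t$. Consequently
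$$YE_\psi f=E_{\psi_Y}f+O\big(e^{-j}\|\psi\|_{m+3}\|f\|_{C^1}\big),\qquad\|\psi_Y\|_L\le C\|\psi\|_{L+2}.$$
Apply (2.3) to $\psi_Y$ and increase $L$. The operator $f\mapsto E_\psi(f-\int f)$ then has norm at most $Ce^{-\delta_1j}\|\psi\|_L$ on $C^1$, and at most $C\|\psi\|_L$ on $C^0$. By real interpolation its norm on $C^{1/2}$ is at most $Ce^{-\delta_1j/2}\|\psi\|_L$.

Finally let $f\in L^\infty(\Gamma\backslash\mathbb H)$ have mean zero. Denote by $f_\sigma$ and $\Psi_\sigma$ the averages of $f$ and $\Psi$ against a smooth radial kernel of radius $\sigma\le1$ on $\mathbb H$. Then $f_\sigma$ has mean zero, $\|f_\sigma\|_{C^1}\le C\sigma^{-1}\|f\|_\infty$, and
$$\|\Psi-\Psi_\sigma\|_{L^1(\mathbb H)}\le C\sigma\|\nabla\Psi\|_{L^1(\mathbb H)}\le C\sigma\|\psi\|_L .$$
The averaging is symmetric and commutes with $G$. Hence (2.3) gives
$$\|E_\psi f\|_\infty\le C(\sigma+\sigma^{-1}e^{-\delta_1j})\|\psi\|_L\|f\|_\infty .$$
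Take $\sigma=e^{-\delta_1j/2}$ and combine this with i) by means of
$$\|h\|_{1/2}\le C\|h\|_\infty^{1/2}\|h\|_{C^1}^{1/2}. \tag{2.4}$$
We obtain the factor $e^{-\delta_1j/4}$. Lemma 2.1 is proved, with $\delta=\delta_1/16$.

*Definition*

Put $p=m+1$ and $|f|_v=\langle v\rangle^p\big(\langle v\rangle\|f\|_\infty+[f]\big)$. Let $\mathcal A$ be the Banach space of measurable functions $w(g,v)$ on $X\times\mathbb R^m$, continuous in $g$, such that
$$w(g\mu,v)=w(g,\mu v)\quad(\mu\in M),\qquad \|w\|=\int|w(\cdot,v)|_v\,dv<\infty .$$
To $w\in\mathcal A$ we attach the operator $W$ on $L^2$ which acts on each horosphere $r=\mathrm{const}$ by
$$W(r)f(u)=\int w(n_ua_r,v)\,f(u+e^{-r}v)\,dv . \tag{2.5}$$

Since $\omega(u,r)/\omega(u\pm e^{-r}v,r)\le C\langle v\rangle^m$, we have
$$\|W\|+\|\omega W\omega^{-1}\|+\|\omega W^\top\omega^{-1}\|\le C\|w\|. \tag{2.6}$$
The product $W_1W_2$ is attached to
$$(w_1*w_2)(g,v)=\int w_1(g,v')\,w_2(gn_{v'},v-v')\,dv' .$$
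By (2.1), $[f_1\cdot f_2(\cdot\,n_{v'})]\le[f_1]\|f_2\|_\infty+C\langle v'\rangle\|f_1\|_\infty[f_2]$. The factor $\langle v'\rangle$ is absorbed by the extra weight on the supremum norm, so
$$\|w_1*w_2\|\le C\|w_1\|\,\|w_2\|. \tag{2.7}$$
Multiplication by a potential $V$ corresponds in (2.5) to $V(g)$ times the Dirac mass at $v=0$.

Let $\operatorname{Re}\nu>0$. By (1.5), the family of operators
$$s\mapsto\int_s^\infty P(r,s)W(r)P(r,s)\,dr \tag{2.8}$$
again has the form (2.5), with the kernel
$$\mathcal Lw(g,v)=\int_0^\infty e^{-2\nu t}\iint q_t(u)\,q_t(v-u-e^{-t}v')\,w(gn_ua_t,v')\,du\,dv'\,dt . \tag{2.9}$$
We define $\mathcal LV$ by the same formula with the Dirac mass at $v'=0$. Since $q_t$ is radial, these kernels have the required symmetry under $M$.

**Proposition 2.** *The operators $\mathcal L:\mathcal A\to\mathcal A$ and $\mathcal L:L^\infty(\Gamma\backslash\mathbb H)\to\mathcal A$ are bounded for $0<\operatorname{Re}\nu<\delta$. They continue holomorphically to $\{|\operatorname{Re}\nu|<\delta,\ \nu\ne0\}$, with norms $\lesssim1+|\nu|^{-1}$.*

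*Proof:* Choose $\theta\in C_c^\infty(-2/3,2/3)$ with $\sum_{j\in\mathbb Z}\theta(t-j)=1$. For $j\ge0$ let $\mathcal L_j$ be given by (2.9) with the additional factor $\theta(t-j)$. Each $\mathcal L_j$ is defined in the whole strip $|\operatorname{Re}\nu|<\delta$. We first consider $w\in\mathcal A$.

a) *The terms which need no cancellation.* Write $v=u+e^{-t}v'+u'$. By (2.1),
$$|f(\cdot\,n_ua_t)|_v\le C\langle u\rangle^{p+1}\langle u'\rangle^{p+1}e^{t/2}\Big(\frac{\langle e^{-t}v'\rangle}{\langle v'\rangle}\Big)^p|f|_{v'} .$$
With Lemma 1.2 this gives $\|\mathcal L_0w\|\lesssim\|w\|$. For $j\ge1$ and $|v'|>e^{j/2}$, the quotient in parentheses is at most $Ce^{-j/2}$. Since $p\ge2$, this range of $v'$ contributes to $\mathcal L_jw$ a term of norm $\lesssim e^{(2\delta-1/2)j}\|w\|$.

In the range $|v'|\le e^{j/2}$, $j\ge1$, we split $w=w^0+w^1$, where $w^0(v')=\int_Xw(g,v')\,dg$.

b) *The part with mean zero.* Replace $v'$ by $\mu v'$, use the symmetry of $w^1$, and average over $\mu\in M$. The contribution of $w^1$ to $\mathcal L_jw(\cdot,v)$ becomes
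$$\int_{|v'|\le e^{j/2}}E_\psi\big(w^1(\cdot,v')\big)\,dv',\qquad \psi=\theta(t-j)\,e^{-2\nu t}q_t(u)\,q_t(v-u-e^{-t}\mu v') .$$
Here $e^{-t}|v'|\le C$, so Lemma 1.2 ii) gives $\|\psi\|_L\lesssim e^{2\delta j}\langle v\rangle^{-p-m-2}$. By Lemma 2.1 ii), this contribution has norm $\lesssim e^{-2\delta j}\|w\|$.

c) *The mean.* The contribution of $w^0$ does not depend on $g$ and equals
$$\int\theta(t-j)e^{-2\nu t}\int_{|v'|\le e^{j/2}}w^0(v')\,(q_t*q_t)(v-e^{-t}v')\,dv'\,dt ,$$
with the ordinary convolution on $\mathbb R^m$. We replace $(q_t*q_t)(v-e^{-t}v')$ by $(q_\infty*q_\infty)(v)$ and then extend the inner integral to all $v'$. By Lemma 1.2 ii), the total error has norm $\lesssim e^{(2\delta-1/2)j}\|w\|$.

The bounds in a), b), c) are summable in $j$ throughout the strip. For $\operatorname{Re}\nu>0$ the remaining main terms from c) add up to
$$\Big(\frac1{2\nu}-\int_0^\infty\theta(t)e^{-2\nu t}dt\Big)\,(q_\infty*q_\infty)(v)\int w^0(v')\,dv' .$$
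This operator of rank one continues to the strip, with a pole only at $\nu=0$. The assertion for $\mathcal A$ follows.

d) *Bounded potentials.* For $j\ge1$ we repeat b) and c) with $v'=0$, using the last assertion of Lemma 2.1. For $j=0$ we use a smooth dyadic partition in $t$ to write $\mathcal L_0V=\sum_{l\ge0}h_l$, where $h_l$ comes from $t\approx2^{-l}$. Lemma 1.2 i) and Lemma 2.1 i) give
$$\int\langle v\rangle^{p+1}\|h_l(\cdot,v)\|_\infty dv\lesssim2^{-l}\|V\|_\infty,\qquad\int\langle v\rangle^{p+1}\|h_l(\cdot,v)\|_{C^1}dv\lesssim\|V\|_\infty .$$
By (2.4) and the Cauchy–Schwarz inequality, $\|h_l\|\lesssim2^{-l/2}\|V\|_\infty$. Proposition 2 is proved.

## §3. Factorization of the resolvent and continuation of the Born series

From now on $\kappa>0$ is fixed, and the constants may depend on it. Put
$$\Sigma=\{\nu:\ |\operatorname{Re}\nu|<\delta,\ \operatorname{Im}\nu<-\kappa/2\}.$$
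For $\operatorname{Re}\nu>0$ consider the weighted terms of the Born series,
$$T_j(\nu)=\omega R_0(VR_0)^j\omega,\qquad j\ge0 .$$

**Proposition 3.** *Let $V\in L^\infty(\Gamma\backslash\mathbb H)$. Each $T_j$ continues holomorphically to $\Sigma$ as an operator on $L^2$, and*
$$\|T_j(\nu)\|\le(C\Lambda^N)^{j+1}\|V\|_\infty^j,\qquad\nu\in\Sigma, \tag{3.1}$$
*with $C$ and $N$ independent of $j$, $\nu$ and $V$.*

*Proof:* We may assume $\|V\|_\infty=1$. By Propositions 1 and 2 and by (2.6), (2.7), there is $B=C\Lambda^N\ge1$ such that on $\Sigma$
$$\|\mathcal L(w_1*w_2)\|\le B\|w_1\|\|w_2\|,\qquad\|\mathcal LV\|\le B,\qquad\|\omega A\omega^{-1}\|\le B,$$
and the left side of (2.6) is at most $B\|w\|$. For complex $\varepsilon$ with $|\varepsilon|<1/(8B^3)$ consider the Riccati equation in integral form,
$$w=\mathcal L(w*w)-\varepsilon\mathcal LV. \tag{3.2}$$
Its right side maps the ball $\|w\|\le1/(4B^2)$ into itself, with Lipschitz constant at most $1/2$. The iterates starting from $0$ converge uniformly to a solution $w$. This solution is holomorphic in $(\nu,\varepsilon)$ and vanishes at $\varepsilon=0$.

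Let $W$ be attached to $w$. For an operator $U$ write $U_\omega=\omega U\omega^{-1}$, and put
$$K_1=A_\omega(1-W_\omega A_\omega)^{-1}\omega,\qquad K_2=A_\omega\big(1-(W^\top)_\omega A_\omega\big)^{-1}\omega .$$
The products inside the parentheses have norm at most $1/4$. Hence $K_1K_2^\top$ is holomorphic for $\nu\in\Sigma$, $|\varepsilon|<1/(8B^3)$, and its norm is at most $4B^2$.

We identify this operator when $\operatorname{Re}\nu>0$. The operator $U=W^2-\varepsilon V$ acts on each horosphere separately. The operator valued kernel of $A^\top UA$ at $(s,s')$ is
$$\int_{\max(s,s')}^\infty P(r,s)U(r)P(r,s')\,dr .$$
The multipliers $P$ commute, and $P(r,s)=P(r,s')P(s',s)$ for $s<s'<r$. By (2.8) and (3.2), the kernel therefore equals $P(s',s)W(s')$ for $s<s'$, and $W(s)P(s,s')$ for $s>s'$. Thus $A^\top UA=A^\top W+WA$, that is,
$$1+\varepsilon A^\top VA=(1-A^\top W)(1-WA). \tag{3.3}$$
For fixed $\nu$ and small $\varepsilon$ the Neumann series also converge without weights. Proposition 1 and (3.3) then give
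$$K_1K_2^\top=\omega A(1+\varepsilon A^\top VA)^{-1}A^\top\omega=\sum_{j\ge0}(-\varepsilon)^jT_j(\nu).$$
So the Taylor coefficients of $K_1K_2^\top$ in $\varepsilon$ continue the operators $(-1)^jT_j$ to $\Sigma$. By Cauchy's inequalities their norms are at most $4B^2(8B^3)^j$. Proposition 3 is proved.

## §4. Estimates on the spectrum, proof of the theorem and further results

Put $\rho=\min(\delta,\kappa)/3$ and $h(k)=\rho/(3\log(3+k))$.

**Proposition 4.** *There is $C_1=C_1(\Gamma,\kappa)$ such that, for $k\ge\kappa$, $|\tau|\le h(k)$ and $j\ge0$,*
$$\|T_j(\tau-ik)\|\le\Big(\frac{C_1\log(3+k)}{k}\Big)^{j+1}\|V\|_\infty^j . \tag{4.1}$$

*Proof:* Let $\|V\|_\infty=1$ and $h=h(k)$. The closed half-disc
$$|\nu-(h-ik)|\le\rho,\qquad\operatorname{Re}\nu\le h,$$
lies in $\Sigma$ and contains $\tau-ik$. On its diameter, self-adjointness gives $\|R_0\|\le|\operatorname{Im}\nu^2|^{-1}\le(hk)^{-1}$, so $\|T_j\|\le(hk)^{-j-1}$ there. On its arc we have (3.1). The harmonic measure of the arc at $\tau-ik$ is
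$$\frac4\pi\arctan\frac{h-\tau}{\rho}\le\frac{3h}\rho=\frac1{\log(3+k)} .$$
Since $\log\|T_j\|$ is subharmonic, the two constants theorem yields
$$\|T_j(\tau-ik)\|^{1/(j+1)}\le\frac1{hk}\,\big(C(3+k)^{N+1}\big)^{1/\log(3+k)}\le\frac{C'}{hk}.$$
Proposition 4 is proved.

*Proof of the Theorem:* Put $H=H_0+V$. The function $k/\log^2(3+k)$ is increasing, so the hypothesis holds with $k_0$ replaced by any $k\ge k_0$. Take $c\le1/(2C_1)$. By (4.1), the series
$$\mathcal R(\nu)=\sum_{j\ge0}(-1)^jT_j(\nu)$$
converges to a holomorphic function on the set $\{\tau-ik:\ k>k_0,\ |\tau|<h(k)\}$, and there
$$\|\mathcal R(\nu)-T_0(\nu)\|\le2C_1^2\,\|V\|_\infty\frac{\log^2(3+k)}{k^2}. \tag{4.2}$$

i) *Absolute continuity.* Let $\tau>0$. Since $V$ is real and $\nu^2$ is not, the function $\varepsilon\mapsto\omega(H_0+\varepsilon V+\nu^2)^{-1}\omega$ is holomorphic near the segment $[0,1]$. Its Taylor series at $0$ is $\sum(-\varepsilon)^jT_j$, which converges for $|\varepsilon|<2$. Hence
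$$\mathcal R(\tau-ik)=\omega\big(H-(k+i\tau)^2\big)^{-1}\omega,\qquad\tau>0 . \tag{4.3}$$
For $f\in\omega L^2$, the function $\lambda\mapsto((H-\lambda)^{-1}f,f)$ therefore continues holomorphically from the upper half-plane through $(k_0^2,\infty)$. By Stone's formula, the spectral measure of $f$ has a real analytic density on this half-line. Such $f$ are dense in $L^2$, so $H$ has no singular spectrum there.

ii) *Absence of gaps.* Choose $b\in C_c^\infty(\{|\eta|<1\})$ with $\int|b|^2=1$. Choose a smooth real function $\chi(r)$ equal to $0$ for $r\le0$ and to $1$ for $r\ge1$. Define $\psi_\nu$ and $f_\nu=(H_0+\nu^2)\psi_\nu$ through their unitary Fourier transforms in $u$:
$$\hat\psi_\nu=b\chi\phi,\qquad\hat f_\nu=-b\,(2\chi'\partial_r\phi+\chi''\phi).$$
The function $f_\nu$ is supported in $0\le r\le1$. By (1.1), the derivatives of $F(|\eta|)$ on $|\eta|\le1$ are bounded uniformly in $\nu$. Hence $\omega^{-1}f_\nu$ depends continuously on $\nu$ in $L^2$, and $\|\omega^{-1}f_\nu\|\le C(1+|\nu|)$.

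For $\operatorname{Re}\nu>0$ we have $\psi_\nu\in L^2$, so $R_0f_\nu=\psi_\nu$. Let $\nu$ tend to $-ik$, where $k>k_0$, and write $\psi,f$ for the limits and $\varphi=\omega^{-1}f$. Integration by parts in $r$ gives
$$\operatorname{Im}\,(T_0(-ik)\varphi,\varphi)=\operatorname{Im}\iint\hat\psi\,\overline{\hat f}\,dr\,d\eta=\lim_{r\to\infty}\int\operatorname{Im}\big(\overline{\hat\psi}\,\partial_r\hat\psi\big)\,d\eta=k .$$
Since $k\ge\kappa$, we have $\|\varphi\|\le Ck$. By (4.2),
$$\operatorname{Im}\,(\mathcal R(-ik)\varphi,\varphi)\ge k-C\|V\|_\infty\log^2(3+k)\ge k/2,$$
provided $c$ is small enough. If $k^2$ were outside the spectrum of $H$, then by (4.3) the left side would be $\operatorname{Im}((H-k^2)^{-1}f,f)=0$. Thus the spectrum of $H$ contains $(k_0^2,\infty)$, and hence its closure. Since $-\Delta+V$ is unitarily equivalent to $H+m^2/4$, the Theorem is proved.

**Corollary 4.1.** *For every real $\Gamma$-invariant $V\in L^\infty(\mathbb H)$, the spectrum of $-\Delta+V$ has finitely many gaps.*

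*Proof:* By the Theorem, all gaps lie below some energy $E$. It remains to apply the known bound for a finite interval. By Selberg's lemma we may assume that $\Gamma$ is torsion free.

For smooth $V$, the spectral projection below a point of a gap belongs to the tensor product of $C_r^*(\Gamma)$ with the compact operators ([Su], [BS]). Its $\Gamma$-trace is an integer. This follows from the surjectivity of the Baum–Connes assembly map for discrete subgroups of $G$ [Ka] and from the $L^2$ index theorem [At]. The trace is faithful, so distinct gaps have distinct traces. By the min-max principle, the traces for gaps below $E$ do not exceed the $\Gamma$-trace of the spectral projection of $-\Delta$ below $E+\|V\|_\infty$, which is finite. So the number of gaps below $E$ is bounded in terms of $\Gamma$ and $E+\|V\|_\infty$.

For bounded $V$, the radial mollifications satisfy $\|V_\sigma\|_\infty\le\|V\|_\infty$ and tend to $V$ in $L^q(\Gamma\backslash\mathbb H)$ for every finite $q$. By the local Sobolev inequality, $-\Delta+V_\sigma$ tends to $-\Delta+V$ in the norm resolvent sense. Any finite family of distinct gaps of the limit gives distinct gaps for small $\sigma$, so the same bound holds for $V$. Corollary 4.1 is proved.
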